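\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{I}\!\mathrm{I}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Hyperbolic fillings of least renormalized volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the renormalized volumes of the hyperbolic $3$-manifolds bounded by a given closed Riemann surface form a well-ordered set of type $\omega^\omega$, and that each value is taken finitely many times. In particular the least value is attained. For a surface of genus two we show that it is negative and is attained only by handlebodies. This settles a conjecture of Maldacena in that genus.
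\end{abstract}
\maketitle

\section{Introduction}

A closed Riemann surface $X$ of genus at least two is the conformal boundary of infinitely many hyperbolic $3$-manifolds, called its fillings. Each has a renormalized volume $V_R$ \cite{KS}, and the AdS/CFT correspondence singles out the filling for which $V_R$ is smallest. Cremaschi, Giovannini and Schlenker \cite[\S1]{CGS} ask which filling this is. They also ask whether a smallest one exists at all, expecting that there are finitely many, and they record a conjecture of Maldacena: every $X$ bounds a handlebody with $V_R<0$ (see also \cite{Sch}). The conjecture has been verified for surfaces with enough short geodesics \cite{VP19,CGS}, and for those with a sufficiently thick classical Schottky uniformization \cite{BVP}. In genus two, the better of the two length criteria requires a geodesic shorter than $\pi(\pi-2)/3\approx 1.2$, whereas the systole can exceed $3$. Physical and numerical evidence that handlebodies have the least volume in genus two is given in \cite{Yin,MRW}.

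In this article we answer the existence and finiteness question in every genus. We do so by proving an analogue of the J{\o}rgensen--Thurston theorem: the renormalized volumes of the fillings of $X$ are well-ordered, and each occurs finitely often (Theorem \ref{thm:order}). We then prove Maldacena's conjecture for every surface of genus two, with the bound $V_R\le 2\pi-\pi^2/\sqrt2<-0.69$ (Theorem \ref{thm:two}). It follows that the smallest filling of any union of genus two surfaces is a disjoint union of handlebodies (Theorem \ref{thm:dominance}). To our knowledge the conjecture was not previously known in any genus. We do not address it in genus three or more.

Our strategy comes from Vargas Pallete \cite{VP17}: pass to a geometric limit of a minimizing sequence, show that $V_R$ is continuous along it, and deform the limit to see what a minimizer can be. There the topology is fixed and the conformal boundary varies. Here the roles are reversed, and of the three degenerations in \cite{VP17} only drilling survives. Section \ref{sec:background} fixes notation and states the results we quote. Section \ref{sec:limits} proves compactness and continuity, adapting the thick-thin argument of \cite[\S5.11--5.12]{Th}. Section \ref{sec:dehn} shows that long Dehn fillings strictly lower $V_R$. The simplicial volume comparison of \cite{VP17} needs a geodesic boundary, so we use the Schl\"afli formula instead, as is done for finite volume in \cite{HK}. Section \ref{sec:bending} bounds $V_R$ on handlebodies. The plan of cutting a handlebody into solid tori and combining an isoperimetric inequality with extremal length is due to \cite{VP19}. We sharpen it by expressing both estimates through the same intersection number with the bending lamination, and we apply it to the level curves of a harmonic form. The main theorems are proved in Section \ref{sec:consequences}.

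\section{Background}\label{sec:background}

Let $S$ be a closed oriented surface, possibly disconnected, whose components have genus at least two. For $X$ in the Teichm\"uller space $\mathcal T(S)$, let $h$ be its hyperbolic metric and $\sigma$ the length of its shortest closed geodesic.

\begin{defi}
A filling of $X$ is a connected, oriented, geometrically finite hyperbolic $3$-manifold $M$ without rank-$1$ cusps, together with a conformal identification of its conformal boundary with $X$. Fillings related by an isometry inducing the identity on $X$ are regarded as equal. A Schottky filling is one for which $M\cup X$ is a handlebody.
\end{defi}

The convex co-compact fillings are those without cusps. Two fillings of points of $\mathcal T(S)$ have the same \emph{type} if they are related by a homeomorphism that extends to the identity of $S$. By quasiconformal deformation theory, each type contains exactly one filling of each $X$ \cite{Mar}.

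Let $\phi$ be the Schwarzian derivative comparing the projective boundary of $M$ with the Fuchsian structure of $X$, and let $|\phi|$ be its pointwise norm for $h$. The Kra--Maskit bound \cite[\S2]{BBB} gives
\begin{equation}\label{eq:KM}
|\phi|\le \tfrac32\coth^2(\sigma/4).
\end{equation}
The Epstein surfaces of $h$ define a map $X\times\mathbb R\to M$ that extends to the identity of $X$ at $s=\infty$. It pulls the metric back to $ds^2+\I_s$, where
\[
\I_s=\tfrac14\,h(A_s\cdot,A_s\cdot),\qquad A_s=e^s\Id+e^{-s}B^* .
\]
Here $B^*$ is self-adjoint with eigenvalues $1\pm2|\phi|$, and $B^*-\Id$ depends linearly on $\phi$ \cite{KS,BBB}. The shape operator of $X\times\{s\}$ is $B=A_s^{-1}\partial_sA_s$. We call $t$ \emph{large} if $e^{2(t-1)}\ge 2(1+2\sup|\phi|)$.

\begin{lem}\label{lem:ends}
If $t$ is large, then $X\times(t-1,\infty)$ embeds isometrically in $M$, and the complement $K_t$ of $X\times(t,\infty)$ is convex. Every geodesic loop based in $X\times[t,\infty)$ has length at least $\min(1,\sigma/4)$.
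\end{lem}

\begin{proof}
For $s\ge t-1$ the eigenvalues of $A_s$ and $\partial_sA_s$ are at least $e^s/2$. So the level surfaces are locally strictly convex, and $\I_s\ge h/16$.

Lift the map to $\Omega\times(t-1,\infty)\to\mathbb H^3$, where $\Omega$ is the domain of discontinuity. By local convexity, the outer half-space tangent to a level surface at any point lifts isometrically to $\Omega\times(t-1,\infty)$. Its ideal boundary is a disk in $\Omega$, on which the lift is the identity \cite[\S2.1]{BBB}. Two overlapping half-spaces meet in a connected set that reaches $\Omega$, so their lifts agree on the overlap. Hence the map is injective. The image of $\Omega\times(t,\infty)$ is a union of open half-spaces, so its complement is convex.

Finally, a geodesic loop of length less than $1$ based in $X\times[t,\infty)$ stays in $X\times(t-1,\infty)$. Its projection to $X$ is essential, so the loop has length at least $\sigma/4$.
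\end{proof}

The set $K_t$ has finite volume, and the renormalized volume is $V_R(M)=\vol(K_t)-w_t(M)$, where
\begin{equation}\label{eq:w}
w_t(M)=\frac14\int_{\partial K_t}\tr B\,da-\pi\chi(S)t
=\frac18\int_X\left(e^{2t}-e^{-2t}(1-4|\phi|^2)\right)dA_h-\pi\chi(S)t .
\end{equation}
It does not depend on $t$. We use the same formula for cone-manifolds with compact singular locus. For a fixed convex co-compact type, $V_R$ is a smooth function on $\mathcal T(S)$, and its differential is a fixed nonzero multiple of $\operatorname{Re}\phi$ \cite{KS}.

\begin{defi}\label{def:drill}
Let $M$ be a filling, and let $K_t^\epsilon$ be $K_t$ with the $\epsilon$-thin parts of the cusps removed. A sequence $M_n$ of fillings or cone-manifolds converges to $M$ by drilling if the following holds for some large $t$ and every small $\epsilon$. For large $n$ there are embeddings $f_n\colon K_t^\epsilon\to M_n$, respecting the markings, whose pulled back metrics converge smoothly to that of $M$. Moreover, $f_n(\partial K_t)$ bounds the infinite volume ends of $M_n$, and the image of each cusp torus bounds either a cusp or a round tube about a closed geodesic, possibly singular.
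\end{defi}

We will quote the following results.

\begin{enumerate}
\item[(F1)] \emph{Dehn filling} (\cite{BO88}, \cite{Br1}, \cite[\S5]{VP17}). Let $M$ be a filling of $X$ and choose some of its cusps. The Dehn fillings of these cusps along slopes tending to infinity are eventually realized by fillings of $X$. These converge to $M$ by drilling, and the lengths of the core geodesics tend to $0$.

\item[(F2)] \emph{Cone deformation} (\cite{Br1,Br2}, \cite[\S6]{BB}). There is $\ell_0>0$ with the following property. Let $M'$ be a filling of $X$, and let $c$ be a nonempty geodesic link in $M'$ of total length less than $\ell_0$. Then there is a smooth family $M_\theta$, $0<\theta\le2\pi$, of geometrically finite cone-manifold structures with angle $\theta$ along $c$ and conformal boundary $X$, such that $M_{2\pi}=M'$. As $\theta\to0$ it converges by drilling to the filling of $X$ of type $M'\setminus c$.

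\item[(F3)] \emph{Schl\"afli formula} \cite{RS}. For a smooth family of hyperbolic metrics on a compact $3$-manifold $N$, with $B$ and $\II$ taken for the outward normal,
\[
2\vol(N)'=J(\partial N),\qquad J(\Sigma):=\int_\Sigma\left((\tr B)'+\tfrac12\langle \I',\II\rangle\right)da .
\]

\item[(F4)] \emph{Positivity} \cite{VP17,BBB}. A convex co-compact manifold with incompressible boundary has $V_R\ge0$.

\item[(F5)] \emph{The convex core} (\cite{EM}, \cite{KT}, \cite[\S2--3]{BBB}). Let $M$ be convex co-compact, and suppose that its convex core has volume $V_C>0$. The boundary of the core is a hyperbolic surface $Y$, bent along a measured lamination $\beta$ of length $L=\ell_Y(\beta)$. The surface $X$ is the grafting of $Y$ along $\beta$, and grafting is continuous in $(Y,\beta)$. The pleating map $\mathbb H^2\to\mathbb H^3$ is the locally uniform limit of the maps obtained by bending along finite approximations of $\beta$. Moreover,
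\[
V_R\le V_C-L/4 .
\]

\item[(F6)] \emph{Extremal length} \cite{Ke,Mi}. The function $\Ext_X(F)$ is continuous in $X$ and in the measured lamination $F$, and is homogeneous of degree two in $F$. For a simple closed curve, it is the reciprocal of the largest modulus of an annulus about the curve. For the horizontal foliation of a holomorphic quadratic differential $q$, it is $\int_X|q|$. It satisfies $i(F,G)^2\le\Ext_X(F)\Ext_X(G)$.
\end{enumerate}

\section{Limits of fillings}\label{sec:limits}

\begin{prop}\label{prop:compact}
Let $X_n\to X$ in $\mathcal T(S)$, and let $M_n$ be fillings of $X_n$ with $V_R(M_n)$ bounded above. Then a subsequence converges by drilling to a filling $M$ of $X$. Along it, the type of $M_n$ is obtained by Dehn filling a fixed, possibly empty, set of cusps of $M$, and the lengths of the core geodesics tend to $0$.
\end{prop}

\begin{proof}
Represent $X_n$ by hyperbolic metrics converging smoothly to $h$. By \eqref{eq:KM} we may assume that the differentials $\phi_n$ converge smoothly, and that one value of $t$ is large for all $n$. The metrics on the ends $S\times(t-1,\infty)$ then converge smoothly on compact sets. By \eqref{eq:w}, the volumes of $K_t(M_n)$ and $K_{t+1}(M_n)$ are bounded.

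Let $\epsilon$ be smaller than the Margulis constant and than the bounds of Lemma \ref{lem:ends}. The $\epsilon$-thin part of $M_n$ then lies in the interior of $K_t(M_n)$. It consists of tubes and rank-$2$ cusps, each with connected boundary, so the $\epsilon$-thick part of $K_t(M_n)$ is connected. A maximal $\epsilon$-separated subset of this thick part gives disjoint embedded balls of radius $\epsilon/2$ in $K_{t+1}(M_n)$. Their number is bounded, and therefore so is the diameter of the thick part. In particular there is only one geometric limit to consider.

Choose base points in $\partial K_t(M_n)$, and pass to a subsequence with a geometric limit $M$. All of $\partial K_t(M_n)$ stays a bounded distance from the base point, so $M$ contains the limits of all the ends. Their complement is convex, has compact boundary, and has finite volume. The injectivity radius is bounded below on the ends, so the thin part of $M$ has finite volume. Thus $M$ is geometrically finite without rank-$1$ cusps, and its conformal boundary is $X$.

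Now take $\epsilon$ so small that the $\epsilon$-thin part of $M$ consists only of cusps. The approximating maps of the geometric convergence nearly preserve the injectivity radius on compact sets. By the diameter bound, their images eventually contain the $\epsilon$-thick part of $K_t(M_n)$. After a small isotopy they therefore carry $K_t^\epsilon$ onto this thick part, as in \cite[Chapter E]{BP}. On $\partial K_t$ they are close to the identity of $S$, and each cusp torus is sent to the boundary of a tube or a cusp. Since $\epsilon$ is arbitrary, the cores of the tubes have lengths tending to $0$. A last subsequence fixes the set of cusps that are replaced by tubes.
\end{proof}

\begin{prop}\label{prop:cont}
If $M_n$ converges to $M$ by drilling, then $V_R(M_n)\to V_R(M)$.
\end{prop}

\begin{proof}
For large $n$ the surfaces $f_n(\partial K_t)$ are strictly convex, so the normal flow gives them conformal metrics at infinity. Multiplied by $e^{-2t}$, these metrics converge smoothly to $h$. By the maximum principle and elliptic estimates, the logarithms of the conformal factors that make them hyperbolic converge smoothly to $0$. Hence $\partial K_t(M_n)$ is a normal graph over $f_n(\partial K_t)$ that tends smoothly to zero. This gives $w_t(M_n)\to w_t(M)$. It also shows that the volume of $K_t(M_n)$, with the tubes and cusps of Definition \ref{def:drill} removed, tends to $\vol(K_t^\epsilon)$.

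A tube with radius $R$, cone angle $\theta$ and core length $\ell$ has volume $\frac12\theta\ell\sinh^2R$ and boundary area $\theta\ell\sinh R\cosh R$. So its volume is at most half its boundary area, and the same holds for a cusp. The boundary areas converge to those of the cusp tori of $K_t^\epsilon$, which tend to $0$ with $\epsilon$. Therefore $\vol K_t(M_n)\to\vol K_t(M)$.
\end{proof}

\section{Dehn filling and the renormalized volume}\label{sec:dehn}

\begin{prop}\label{prop:strict}
Let $M'$, $c$ and $M_\theta$ be as in {\rm(F2)}, and let $M$ be the filling of $X$ of type $M'\setminus c$. If $\ell(\theta)$ is the length of the singular locus of $M_\theta$, then
\[
V_R(M)-V_R(M')=\frac12\int_0^{2\pi}\ell(\theta)\,d\theta>0 .
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:cont} it suffices to show that $V_R(M_\theta)'=-\ell(\theta)/2$, where a prime denotes $d/d\theta$. Work near a fixed value of $\theta$, with $t$ sufficiently large and $R$ small. Remove from $K_t$ the tubes of radius $R$ about $c$ and small neighbourhoods of the cusps, and call the result $N$. Since the conformal boundary is fixed, we can parametrize $\partial K_t$ so that $h$ does not depend on $\theta$. Give each torus $T\subset\partial N$ the normal pointing out of its tube or cusp. Then (F3) reads
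\[
2\vol(N)'=J(\partial K_t)-\sum_TJ(T).
\]

\textbf{Cusps.} Here $B=\Id$, so $J(T)=\area(T)'$. This is twice the derivative of the volume of the cusp.

\textbf{Tubes.} Let $\ell_j$ be the length of the core. In coordinates on $\mathbb R^2/\mathbb Z^2$,
\[
\I=\sinh^2\!R\,(\theta\,dx+\tau\,dy)^2+\cosh^2\!R\;\ell_j^2\,dy^2 ,
\]
where $\tau$ is the twist. The principal curvatures $\coth R$ and $\tanh R$ are constant, and
\[
\tfrac12\langle \I',\II\rangle=\theta^{-1}\coth R+\ell_j'\ell_j^{-1}\tanh R .
\]
Multiplying by the area gives
\[
J(T)=\ell_j\cosh^2R+\theta\ell_j'\sinh^2R=\left(\theta\ell_j\sinh^2R\right)'+\ell_j .
\]
The first term on the right is twice the derivative of the volume of the tube. Summing over the tori, we obtain $2\vol(K_t)'=J(\partial K_t)-\ell(\theta)$.

\textbf{The outer boundary.} Write $A=A_t$, so that $B=2e^tA^{-1}-\Id$. Since $h$ is fixed,
\[
(\tr B)'=-2e^t\tr(A^{-2}A'),\qquad
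\tfrac12\langle \I',\II\rangle=\tr\left((2e^tA^{-2}-A^{-1})A'\right).
\]
The sum of these is $-(\log\det A)'$. We also have $da=\frac14\det A\,dA_h$ and $\det A=e^{2t}+2+e^{-2t}(1-4|\phi|^2)$. Comparing with \eqref{eq:w},
\[
J(\partial K_t)=e^{-2t}\int_X(|\phi|^2)'\,dA_h=2w_t' .
\]
Hence $V_R'=\vol(K_t)'-w_t'=-\ell(\theta)/2$.
\end{proof}

\begin{cor}\label{cor:below}
If a filling $M$ of $X$ has $k\ge1$ cusps, then $V_R(M)$ is a limit of strictly smaller renormalized volumes of fillings of $X$ with $k-1$ cusps.
\end{cor}

\begin{proof}
Apply (F1) to one cusp, and use Propositions \ref{prop:cont} and \ref{prop:strict}.
\end{proof}

\section{Compressing disks and bending}\label{sec:bending}

In this section $M$ is a Schottky filling of a surface $X$ of genus $g$. A \emph{meridian} is an essential simple closed curve on $S$ that bounds a disk in the handlebody. In the three lemmas below we assume $V_C>0$ and use the notation of (F5). The first lemma keeps the area term in the Gauss--Bonnet proof of the inequality $i(\beta,\gamma)\ge2\pi$ (compare \cite{BO04}).

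\begin{lem}\label{lem:disk}
Let $\gamma$ be a meridian, realized as a geodesic of $Y$. For every $\epsilon>0$ it bounds a Lipschitz singular disk in $M$ of area at most $i(\beta,\gamma)-2\pi+\epsilon$. In particular $i(\beta,\gamma)\ge2\pi$.
\end{lem}

\begin{proof}
First consider a closed polygon in $\mathbb H^3$ with $m$ vertices in general position and exterior angles $\theta_1,\dots,\theta_m$. Cone it from a vertex, which produces $m-2$ triangles. At the $j$th vertex the angles of these triangles add up to at least $\pi-\theta_j$. So the cone has area at most
\begin{equation}\label{eq:GB}
(m-2)\pi-\sum_j(\pi-\theta_j)=\sum_j\theta_j-2\pi .
\end{equation}

The curve $\gamma$ lifts to a closed curve $\tilde\gamma$ in $\mathbb H^3$, so it is not a leaf of $\beta$. Choose a point of $\gamma$ off the support of $\beta$, and lift $\gamma$ to a segment $[x_0,x_1]\subset\mathbb H^2$ starting at that point. Let $p$ be the pleating map, so that $\tilde\gamma=p([x_0,x_1])$.

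Approximate $\beta$ along the segment by finitely many of its leaves, with total weight $i(\beta,\gamma)$. Let $p_n\to p$ be the corresponding bending maps, normalized to agree with $p$ near $x_0$. Then $p_n([x_0,x_1])$ is a polygonal arc. Crossing a leaf rotates the tangent vector about that leaf by its weight, so the exterior angles of the arc add up to at most $i(\beta,\gamma)$.

All the maps $p_n$ are isometric on fixed neighbourhoods of $x_0$ and $x_1$. So the first and last edges of the arc have lengths bounded below, and their positions and directions at the endpoints converge to those of $\tilde\gamma$ at $p(x_0)=p(x_1)$. Move the final endpoint to $p(x_0)$ and perturb the vertices into general position. We obtain closed polygons of bounded length, converging uniformly to $\tilde\gamma$, whose exterior angles add up to at most $i(\beta,\gamma)+o(1)$. The geodesic homotopy from such a polygon to $\tilde\gamma$ has area $o(1)$. Attaching it to the cone and using \eqref{eq:GB} gives the disk.
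\end{proof}

\begin{lem}\label{lem:volume}
Let $\gamma_1,\dots,\gamma_k$ be disjoint, pairwise non-isotopic meridians whose disks cut the handlebody into balls and solid tori. Then
\[
V_C\le 2\pi(g-1-k)+\sum_{j=1}^k i(\beta,\gamma_j).
\]
In particular, if $g=2$ then $V_C\le i(\beta,\gamma)$ for every meridian $\gamma$.
\end{lem}

\begin{proof}
Realize the curves as geodesics of $Y$, and let $D_j$ be the disks of Lemma \ref{lem:disk}. Let $Y'$ be a component of $Y$ cut along these geodesics. The image $G$ of $\pi_1(Y')$ in $\pi_1(M)$ is trivial or infinite cyclic. Lift $Y'$ to $\mathbb H^3/G$ and cap its boundary curves with lifts of the disks $D_j$. The result is a $2$-cycle $Z$. Since $H_2(\mathbb H^3/G)=0$, it bounds a $3$-chain.

Take cylindrical coordinates $(r,\vartheta,s)$ about the axis of $G$, or about any geodesic if $G$ is trivial. The form $\eta=\frac12\sinh^2r\,d\vartheta\wedge ds$ is smooth and $G$-invariant. It is a primitive of the volume form, and its norm is $\frac12\tanh r\le\frac12$. So the chain has signed volume at most $\frac12\area(Z)$.

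Project these chains to $M$ and add them over all components $Y'$. Each disk appears twice in the boundary, with opposite orientations, so the sum has boundary $Y$. Since $H_3(M)=0$, its signed volume is $V_C$. Therefore
\[
V_C\le\tfrac12\area(Y)+\sum_j\area(D_j)\le2\pi(g-1)+\sum_j\left(i(\beta,\gamma_j)-2\pi+\epsilon\right).
\]
Let $\epsilon\to0$. In genus two, any compressing disk cuts the handlebody into one or two solid tori, so we may take $k=1$.
\end{proof}

The next lemma is a standard fact about grafting (compare \cite{Ta}). We include its short proof.

\begin{lem}\label{lem:ext}
We have $\Ext_X(\beta)\le L$.
\end{lem}

\begin{proof}
Grafting $Y$ along a simple closed geodesic $\delta$ with weight $u$ inserts an annulus of modulus $u/\ell_Y(\delta)$. On the grafted surface we thus have $\Ext(u\delta)\le u^2\ell_Y(\delta)/u=\ell_Y(u\delta)$. Weighted simple closed curves are dense among measured laminations, and grafting, length and extremal length are continuous.
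\end{proof}

\begin{prop}\label{prop:bound}
Let $M$ be a Schottky filling of a surface $X$ of genus two. Let $F=\sum u_j\gamma_j$ be a weighted multicurve of meridians with $\sum u_j\ge1$ and $E:=\Ext_X(F)<\pi$. Then
\[
V_R(M)\le2\pi-\frac{\pi^2}{E}.
\]
\end{prop}

\begin{proof}
With the type of $M$ and $F$ fixed, both sides are continuous in $X$. Schottky groups that preserve a plane are nowhere dense, so we may assume $V_C>0$.

Let $b=\min_j i(\beta,\gamma_j)$. Lemma \ref{lem:disk} gives $b\ge2\pi$, and Lemma \ref{lem:volume} gives $V_C\le b$. Since $\sum u_j\ge1$, (F6) and Lemma \ref{lem:ext} give
\[
b^2\le i(\beta,F)^2\le \Ext_X(\beta)\Ext_X(F)\le LE .
\]
By (F5),
\[
V_R(M)\le V_C-\frac L4\le b-\frac{b^2}{4E}.
\]
The right side decreases in $b$ for $b\ge2E$, and $b\ge2\pi>2E$. So it is at most its value at $b=2\pi$.
\end{proof}

It remains to find $F$. Let $\mu(X)$ be the minimum of $\int_X\alpha\wedge*\alpha$ over the nonzero real harmonic $1$-forms $\alpha$ with integer periods. This is the first minimum of the period lattice, studied in \cite{BS}.

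\begin{lem}\label{lem:multicurve}
Every $X$ of genus two has $\mu(X)\le\sqrt2$, and carries a weighted multicurve $F=\sum u_j\gamma_j$ with $\sum u_j\ge1$ and $\Ext_X(F)=\mu(X)$.
\end{lem}

\begin{proof}
The Hodge inner product on $H^1(X;\mathbb R)$ is obtained by composing the intersection form with the complex structure $*$. Both have determinant $1$, so $H^1(X;\mathbb Z)$ is a lattice of rank four and covolume $1$. Hermite's constant in dimension four is $\sqrt2$ \cite{CS}, so $\mu(X)\le\sqrt2$.

Let $\alpha$ realize $\mu(X)$, and write $\alpha=df$ with $f\colon X\to\mathbb R/\mathbb Z$. The form $*\alpha$ is closed and has nonzero integral on each component of a regular level set of $f$, so these components are essential. The complement of the singular leaves is a finite union of cylinders foliated by them. Let $\gamma_j$ be the cores of these cylinders, and let $u_j$ be their heights measured by $|\alpha|$. As $f$ is onto, $\sum u_j\ge1$. Finally, $F$ is the horizontal foliation of $q=-(\alpha+i{*\alpha})^2$. By (F6), $\Ext_X(F)=\int_X|q|=\mu(X)$.
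\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{theorem}\label{thm:order}
Let $X\in\mathcal T(S)$.
\begin{enumerate}
\item The renormalized volumes of the fillings of $X$ form a closed, well-ordered subset of $\mathbb R$ of order type $\omega^\omega$. Each value is taken by finitely many fillings.
\item The least value $V_{\min}(X)$ is attained, and only by convex co-compact fillings.
\item Near $X$, every minimizing filling has the type of one of the finitely many minimizers at $X$. So $V_{\min}$ is locally the minimum of finitely many smooth functions.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $M_n$ be pairwise distinct fillings of $X$ with $V_R(M_n)$ bounded above. By Propositions \ref{prop:compact} and \ref{prop:cont}, a subsequence converges by drilling to a filling $M$ of $X$, and $V_R(M_n)\to V_R(M)$. If no cusp of $M$ were filled, then $M_n$ would have the type of $M$ and so would equal $M$. Hence $M_n$ has fewer cusps than $M$, and $M$ is obtained from it by drilling a link whose length tends to $0$. By Proposition \ref{prop:strict}, $V_R(M_n)<V_R(M)$ for large $n$.

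Thus every such sequence has a subsequence whose volumes converge strictly from below to the volume of a filling. In particular, no infinite sequence of distinct fillings has non-increasing volumes. So the set of volumes is closed and well-ordered, and each value is taken finitely often.

Let $\mathcal V_k$ be the set of volumes of fillings with at least $k$ cusps. By the first paragraph, every accumulation point of $\mathcal V_k$ lies in $\mathcal V_{k+1}$. The converse is Corollary \ref{cor:below}. So $\mathcal V_k$ is the $k$th derived set of $\mathcal V_0$.

Each $\mathcal V_k$ is nonempty. Indeed, by \cite{My} any compact connected oriented $3$-manifold bounded by $S$ contains a link with $k+1$ components whose exterior is irreducible, boundary irreducible, atoroidal and anannular. Thurston's hyperbolization theorem and a quasiconformal deformation make its complement a filling of $X$. Also $\min\mathcal V_k\to\infty$, since by Proposition \ref{prop:compact} fillings of bounded volume have boundedly many cusps. So every proper initial segment of $\mathcal V_0$ has finite Cantor--Bendixson rank, and these ranks are unbounded. The order type is therefore $\omega^\omega$, which proves (1).

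A nonempty well-ordered set has a least element, and by Corollary \ref{cor:below} a filling with a cusp does not realize it. This proves (2).

For (3), let $X_n\to X$ and let $M_n$ be a minimizer for $X_n$. Comparing $M_n$ with the deformations of a fixed minimizer for $X$ gives $\limsup V_R(M_n)\le V_{\min}(X)$. By Propositions \ref{prop:compact} and \ref{prop:cont}, a subsequence converges by drilling to a minimizer $M$ for $X$. By (2) it has no cusps, so along the subsequence $M_n$ has the type of $M$.
\end{proof}

By part (1), every nonempty family of fillings of $X$ has a least volume, attained by finitely many of its members. This applies to the convex co-compact fillings, which answers the question in \cite[\S1.2.1]{CGS}. It also applies to the Schottky fillings.

\begin{theorem}\label{thm:two}
Every closed Riemann surface $X$ of genus two has a Schottky filling $M$ with
\[
V_R(M)\le2\pi-\frac{\pi^2}{\mu(X)}\le2\pi-\frac{\pi^2}{\sqrt2}<-0.69 .
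\]
\end{theorem}

\begin{proof}
Take $F$ from Lemma \ref{lem:multicurve} and extend its support to a pants decomposition. There is a handlebody bounded by $S$ in which all the curves of this decomposition are meridians. Let $M$ be the filling of $X$ of that type. Since $\Ext_X(F)=\mu(X)\le\sqrt2<\pi$, Proposition \ref{prop:bound} applies.
\end{proof}

The genus was used twice. One meridian suffices in Lemma \ref{lem:volume}, and Hermite's constant $\sqrt2$ is smaller than $\pi/2$.

In the next statement we allow disconnected fillings. By this we mean disjoint unions of fillings whose boundaries partition the components of $X$, with $V_R$ defined as the sum.

\begin{theorem}\label{thm:dominance}
Suppose that every component of $X$ has genus two. Among all fillings of $X$, connected or not, the least renormalized volume is attained. Every filling that attains it is a disjoint union of Schottky manifolds, one for each component of $X$.
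\end{theorem}

\begin{proof}
There are finitely many partitions of the components. So by Theorem \ref{thm:order} the least value is attained, and each component $M$ of a minimizer is convex co-compact.

If $M$ had incompressible boundary, then $V_R(M)\ge0$ by (F4). Replacing $M$ with the Schottky fillings of its boundary components given by Theorem \ref{thm:two} would lower the volume. So some boundary component of $M$ compresses.

Cut the compactification of $M$ along a compressing disk. The compressed surface becomes one or two tori, and each resulting piece has one of them in its boundary. The pieces are irreducible, and their fundamental groups inject into $\pi_1(M)$, which contains no $\mathbb Z^2$. Hence the tori compress and the pieces are solid tori. So $M$ is a handlebody of genus two.
\end{proof}

In particular, if $X$ has genus two, then the Fuchsian manifold bounded by $X$ and its mirror image is never the smallest filling of that pair. It exceeds the minimum by at least $\sqrt2\,\pi^2-4\pi>1.39$.

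\begin{cor}
In genus two, $V_{\min}$ is differentiable at $X$ if and only if $X$ has a unique filling of least renormalized volume. This holds on an open dense subset of $\mathcal T(S)$ of full measure.
\end{cor}

\begin{proof}
By Theorem \ref{thm:dominance} the minimizers are Schottky fillings. Such a filling is determined by $\phi$, since $\phi$ determines the developing map and the holonomy, whose image is the whole Schottky group. Distinct minimizers therefore give distinct differentials $dV_R$. A minimum of finitely many smooth functions is differentiable at a point exactly when the functions attaining it there have the same differential. So the first claim follows from Theorem \ref{thm:order}(3). That statement also shows that uniqueness is an open condition and that $V_{\min}$ is locally Lipschitz, hence differentiable almost everywhere.
\end{proof}

\begin{thebibliography}{MRW16}

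\bibitem[BP92]{BP} R. Benedetti and C. Petronio, \emph{Lectures on hyperbolic geometry}, Springer, 1992.

\bibitem[BO88]{BO88} F. Bonahon and J.-P. Otal, \emph{Vari\'et\'es hyperboliques \`a g\'eod\'esiques arbitrairement courtes}, Bull. London Math. Soc. 20 (1988).

\bibitem[BO04]{BO04} F. Bonahon and J.-P. Otal, \emph{Laminations mesur\'ees de plissage des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 160 (2004).

\bibitem[BBB19]{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian derivatives, projective structures, and the Weil--Petersson gradient flow for renormalized volume}, Duke Math. J. 168 (2019).

\bibitem[BB04]{BB} J. Brock and K. Bromberg, \emph{On the density of geometrically finite Kleinian groups}, Acta Math. 192 (2004).

\bibitem[BVP23]{BVP} J. Brock and F. Vargas Pallete, \emph{W-volume for planar domains with circular boundary}, arXiv:2312.00230.

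\bibitem[Br04a]{Br1} K. Bromberg, \emph{Rigidity of geometrically finite hyperbolic cone-manifolds}, Geom. Dedicata 105 (2004).

\bibitem[Br04b]{Br2} K. Bromberg, \emph{Hyperbolic cone-manifolds, short geodesics, and Schwarzian derivatives}, J. Amer. Math. Soc. 17 (2004).

\bibitem[BS94]{BS} P. Buser and P. Sarnak, \emph{On the period matrix of a Riemann surface of large genus}, Invent. Math. 117 (1994).

\bibitem[CS99]{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem[CGS24]{CGS} T. Cremaschi, V. Giovannini and J.-M. Schlenker, \emph{Filling Riemann surfaces by hyperbolic Schottky manifolds of negative volume}, arXiv:2405.07598.

\bibitem[EM87]{EM} D. B. A. Epstein and A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111, 1987.

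\bibitem[HK05]{HK} C. Hodgson and S. Kerckhoff, \emph{Universal bounds for hyperbolic Dehn surgery}, Ann. of Math. 162 (2005).

\bibitem[KT92]{KT} Y. Kamishima and S. P. Tan, \emph{Deformation spaces on geometric structures}, Adv. Stud. Pure Math. 20, 1992.

\bibitem[Ke80]{Ke} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[KS08]{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem[Ma74]{Mar} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).

\bibitem[MRW16]{MRW} H. Maxfield, S. Ross and B. Way, \emph{Holographic partition functions and phases for higher genus Riemann surfaces}, Classical Quantum Gravity 33 (2016).

\bibitem[Mi93]{Mi} Y. Minsky, \emph{Teichm\"uller geodesics and ends of hyperbolic 3-manifolds}, Topology 32 (1993).

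\bibitem[My93]{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).

\bibitem[RS99]{RS} I. Rivin and J.-M. Schlenker, \emph{The Schl\"afli formula in Einstein manifolds with boundary}, Electron. Res. Announc. Amer. Math. Soc. 5 (1999).

\bibitem[Sc25]{Sch} J.-M. Schlenker, \emph{Volume functions and boundary data of 3-dimensional hyperbolic manifolds}, arXiv:2510.05627.

\bibitem[Ta97]{Ta} H. Tanigawa, \emph{Grafting, harmonic maps and projective structures on surfaces}, J. Differential Geom. 47 (1997).

\bibitem[Th79]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem[VP17]{VP17} F. Vargas Pallete, \emph{Additive continuity of the renormalized volume under geometric limits}, arXiv:1708.04009.

\bibitem[VP19]{VP19} F. Vargas Pallete, \emph{Upper bounds on renormalized volume for Schottky groups}, preprint, 2019.

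\bibitem[Yi08]{Yin} X. Yin, \emph{On non-handlebody instantons in 3D gravity}, J. High Energy Phys. (2008).

\end{thebibliography}

\end{document}
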